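\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\veps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\widetilde}
\allowdisplaybreaks

\begin{document}

\title{\textsc{\Large\textbf{Finite time collapse for the Navier--Stokes equations\\ of granular gases}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize
We consider the viscous, heat-conducting equations of a dilute gas of inelastic hard spheres, on the torus of dimension $d\geq2$. Formal and numerical studies predict that viscosity and heat conduction cannot keep the density of such a gas bounded.

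We prove this prediction. For a class of smooth data with strictly positive density and temperature, which contains an open set of data with cubic symmetry, the density blows up at one point like $(T-t)^{-d}$, while the temperature vanishes there like $(T-t)^{2d-2}$.

We also show that, in every large enough box, the collapse is produced by arbitrarily small smooth perturbations of the homogeneous cooling state.
\par}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35B44 (primary); 35Q35, 76T25, 35K65 (secondary).}

\paragraph*{\small Keywords:}{\footnotesize granular gases; temperature-dependent viscosity; finite time blow-up; thermal collapse; clustering instability.}

\section{Introduction}

Following Haff \cite{Haff}, a dilute gas of inelastic hard spheres is described at the macroscopic level by the \emph{granular Navier--Stokes equations}
\begin{equation}\label{eq:GNS}
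\left\{\begin{aligned}
&\p_t\rho+\dv(\rho u)=0,\\
&\rho\,D_tu+\nabla(\rho\theta)=\nu\dv\big(\sqrt\theta\;\Sy(\nabla u)\big),\\
&\tfrac d2\,\rho\,D_t\theta+\rho\theta\dv u=\dv\big(\kappa\sqrt\theta\,\nabla\theta+\mu\,\theta^{3/2}\nabla\log\rho\big)
+\tfrac\nu2\sqrt\theta\,|\Sy(\nabla u)|^2-\zeta\rho^2\theta^{3/2}.
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho>0$, the velocity $u\in\R^d$ and the granular temperature $\theta>0$. We write $D_t=\p_t+u\cdot\nabla$, $(\nabla u)_{ij}=\p_ju_i$ and $\Sy(A)=A+A^T-\frac2d(\tr A)I$. The space variable lies in $\T^d=(\R/2\pi\mathbb Z)^d$, with $d\geq2$. The constants $\nu,\kappa,\zeta>0$ and $\mu\in\R$ are arbitrary, and are fixed throughout the paper. This is the system obtained from the inelastic Boltzmann equation by the Chapman--Enskog method \cite{BDKS,SG}; see \cite{BP,Vil,CHMR} for surveys.

Two properties of \eqref{eq:GNS} matter here. Collisions destroy energy, through the last term, and do so faster where the gas is denser. Moreover, viscosity and heat conductivity both degenerate when $\theta$ tends to $0$.

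\medbreak
The interest in singularities of \eqref{eq:GNS} comes from the formation of clusters. The system has the explicit solution
\begin{equation}\label{eq:HCS}
\rho=\lambda,\qquad u=0,\qquad \theta=(1+\zeta\lambda t/d)^{-2},
\end{equation}
called the \emph{homogeneous cooling state}. The number $\lambda$ measures the size of the box in mean free paths: by scaling, one may equally take unit density in a box of side $2\pi\lambda$. For large $\lambda$ this state is linearly unstable, and simulations show the growth of dense, cold clusters \cite{GZ,McN}. The question is whether this process ends in a singularity.

The available answers concern the ideal system $\nu=\kappa=\mu=0$. Efrati, Livne and Meerson \cite{ELM} observed numerically, in one dimension, that the cooled gas moves almost by inertia and that its density blows up. Fouxon, Meerson, Assaf and Livne \cite{FMAL} found exact one-dimensional solutions whose density blows up. Rozanova \cite{Roz} proved finite time loss of smoothness in every dimension, by means of integral identities. For the viscous, heat-conducting system, Kolvin, Livne and Meerson \cite{KLM} argued, from formal analysis and simulations, that diffusion cannot stop this \emph{thermal collapse} when $d\geq2$. To the best of our knowledge, no singularity has been proved to form in \eqref{eq:GNS} from smooth positive data of finite mass and energy.

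For molecular gases, viscous blow-up from smooth positive data was established by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. It was extended to the torus in \cite{CGSS}, to density-dependent viscosities by Chen, Liu and Zhu \cite{CLZ}, and to the heat-conducting system with constant coefficients by Gu and Huang \cite{GH}. These results are three-dimensional and are built on imploding solutions of the Euler equations. They do not apply to \eqref{eq:GNS}, where cooling changes the leading order balance.

\medbreak
In this paper we answer the question for the full system \eqref{eq:GNS}, in every dimension $d\geq2$. We obtain:
\begin{enumerate}[(i)]
\item finite time blow-up of the density from smooth positive data, with sharp bounds in space and time and exact asymptotics at the singular point;
\item the same blow-up from arbitrarily small perturbations of \eqref{eq:HCS}, for each fixed large $\lambda$.
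\end{enumerate}

Our starting point is the work of Fanelli and Granero-Belinch\'on \cite{FG} on one-dimensional models of turbulence, which develops a method of Bae and Granero-Belinch\'on \cite{BG}. There, parity fixes a point at which the diffusion coefficient vanishes for all times, and at that point the equations reduce to ODEs of Riccati type. System \eqref{eq:GNS} has a related structure. It is a compressible analogue of Prandtl's model of turbulence, with $\theta$ in the role of the turbulent energy.

We replace parity by the symmetries of the cube. They force $\nabla u(t,0)=g(t)I$, so there is no viscous heating at the origin. If the forces and the heat flux could be neglected there, then $g$ and the collision frequency $\omega=(\rho\sqrt\theta)(t,0)$ would solve
\begin{equation}\label{eq:ODE}
g'=-g^2,\qquad\qquad \omega'=-(d+1)\,g\,\omega-\frac\zeta d\,\omega^2 .
\end{equation}
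For $g(0)<0$, this gives $\rho\sim(T-t)^{-d}$ and $\theta\sim(T-t)^{2d-2}$ at the origin.

In contrast with \cite{FG}, our diffusion coefficients are positive at every time $t<T$, so the ODEs never close exactly. The degenerate point appears only at time $T$, and we must show that it appears fast enough. The collapsing region has width $(T-t)^{3/2}$, while the mean free path $1/\rho$ is of order $(T-t)^d$. Their ratio, the local Knudsen number $(T-t)^{d-3/2}$, tends to $0$ exactly when $d\geq2$. Most of the paper is spent turning this observation into estimates.

We use three further ideas from the literature. Perturbing a pressureless collapse in Lagrangian variables was done for stars by Guo, Had\v zi\'c and Jang \cite{GHJ}. The gain obtained by measuring many derivatives on a shrinking scale is familiar from \cite{MRRS,BSV}. For item (ii) we use the approximate solutions of Grenier \cite{Gre}.

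\medbreak
Section \ref{s:wp} contains the local theory, together with a stability estimate which is uniform in the Knudsen number. Item (i) is Theorem \ref{t:main}, proved in Section \ref{s:blow}. Item (ii) is Theorem \ref{t:small}, proved in Section \ref{s:small}.

\section{Local well-posedness}\label{s:wp}

When $\mu\neq0$, the temperature equation contains second derivatives of $\rho$. For this reason we include a proof of the following statement.

\begin{thm}\label{t:wp}
Let $(\rho_0,u_0,\theta_0)\in C^\infty(\T^d)$, with $\rho_0,\theta_0>0$. Then \eqref{eq:GNS} has a unique maximal smooth solution with $\rho,\theta>0$, defined on an interval $[0,T)$. If $T<\infty$, then $\|(\log\rho,u,\log\theta)(t)\|_{C^2}$ is unbounded on $[0,T)$.
\end{thm}

\subsection{Rescaled unknowns}

Given $\lambda\geq1$ and $M>0$, we write a solution of \eqref{eq:GNS} in the form
\begin{equation}\label{eq:scale}
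\Big(\lambda\,\rho\,,\ M\,u\,,\ \frac{M^2}{\lambda^2}\,c^2\Big)(Mt,x),
\end{equation}
for new unknowns $(\rho,u,c)$ with $c>0$. Set $\veps=1/\lambda$, $\phi=\log\rho$, $\psi=\log c$ and $a=e^{\psi-\phi}$. Then \eqref{eq:GNS} is equivalent to the case $\gamma=0$ of the following system for $W=(\phi,u,\psi)$:
\begin{equation}\label{eq:W}
\left\{\begin{aligned}
D_t\phi&=-\dv u,\\
D_tu&=\gamma u+\veps^2\Big[\nu a\big(Lu+\Sy(\nabla u)\nabla\psi\big)-e^{2\psi}\nabla(\phi+2\psi)\Big],\\
D_t\psi&=\gamma+\frac1d\Big[-\dv u+\frac\nu2e^{-\phi-\psi}|\Sy(\nabla u)|^2-\zeta e^{\phi+\psi}\Big]+Q,
\end{aligned}\right.
\end{equation}
where
\begin{equation}\label{eq:Q}
L=\Delta+\Big(1-\frac2d\Big)\nabla\dv,\qquad\quad
Q=\frac{\veps^2a}{d}\,\big(\Delta+3\nabla\psi\cdot\nabla\big)(2\kappa\psi+\mu\phi).
\end{equation}
The value $\gamma=1$ will be needed in Section \ref{s:small}. For $\gamma=0$, the second equation also reads
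\begin{equation}\label{eq:mom}
\rho\,D_tu=\veps^2\dv\big(\nu c\,\Sy(\nabla u)-\rho c^2I\big).
\end{equation}

\subsection{A stability estimate}

For an integer $j$, define
\[
\|W\|_{j,\veps}^2=\|W\|_{H^j}^2+\|u\|_{H^{j+1}}^2+\veps^2\|\phi\|_{H^{j+1}}^2 .
\]

\begin{lemma}\label{l:stab}
Let $j\geq d+5$, $0<\veps\leq1$ and $\gamma\in\{0,1\}$. On $[t_1,t_2]$, let $W$ be a smooth solution of \eqref{eq:W}, and let $W^\flat$ be a smooth function solving \eqref{eq:W} up to an additive error $\mathcal R$. Assume that $\|W\|_{C^2}\leq K$ and $\|W^\flat\|_{C^{j+3}}\leq K$ on this interval. Then $\wt W=W-W^\flat$ satisfies
\[
\|\wt W(t)\|_{j,\veps}^2\leq C_*e^{C_*(t-t_1)}\|\wt W(t_1)\|_{j,\veps}^2+C_*\int_{t_1}^te^{C_*(t-t')}\|\mathcal R(t')\|_{H^{j+1}}^2\,dt',
\]
where $C_*$ depends on $j$ and $K$, but not on $\veps$.
\end{lemma}

\begin{proof}
We write $\|\cdot\|_i$ for the $H^i$ norm, and $C$ for constants depending on $j$ and $K$. Put the second order terms in divergence form. The remaining terms which carry the factor $\veps^2$ are smooth functions $f(W,\nabla W)$. For $1\leq i\leq j+1$ and $|\alpha|\leq i$, Moser's product, composition and commutator estimates \cite[Chapter 13]{Tay} give
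\begin{gather*}
\big\|\p^\alpha(a\nabla W-a^\flat\nabla W^\flat)-a\nabla\p^\alpha\wt W\big\|_0
+\big\|f(W,\nabla W)-f(W^\flat,\nabla W^\flat)\big\|_{i-1}\leq C\|\wt W\|_i,\\
\big\|\p^\alpha(u\cdot\nabla v-u^\flat\cdot\nabla v^\flat)-u\cdot\nabla\p^\alpha\wt v\big\|_0\leq C\big(\|\wt v\|_i+\|\wt u\|_i\big)\qquad\text{for }v\in\{\phi,u,\psi\}.
\end{gather*}
The square brackets in the third equation, computed on $W$ and on $W^\flat$, differ in $H^j$ by at most $C(\|\wt W\|_j+\|\wt u\|_{j+1})$. Since $a\geq1/C$ and $1-2/d\geq0$, integration by parts and Young's inequality yield
\begin{align*}
\frac d{dt}\|\wt\phi\|_i^2&\leq C\|\wt\phi\|_i\big(\|\wt\phi\|_i+\|\wt u\|_{i+1}+\|\mathcal R\|_i\big),\qquad i=j,\,j+1,\\
\frac d{dt}\|\wt u\|_{j+1}^2+\frac{\veps^2}C\|\wt u\|_{j+2}^2&\leq C\big(\|\wt W\|_{j,\veps}^2+\veps^2\|\wt\psi\|_{j+1}^2+\|\mathcal R\|_{j+1}^2\big),\\
\frac d{dt}\|\wt\psi\|_j^2+\frac{\veps^2}C\|\wt\psi\|_{j+1}^2&\leq C\big(\|\wt W\|_{j,\veps}^2+\|\mathcal R\|_j^2\big).
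\end{align*}
Let $E=\|\wt\phi\|_j^2+\veps^2\|\wt\phi\|_{j+1}^2+\|\wt u\|_{j+1}^2+A\|\wt\psi\|_j^2$. If $A=A(j,K)$ is large, the third line absorbs the term $\veps^2\|\wt\psi\|_{j+1}^2$ in the second. By Young's inequality, the second line absorbs $\veps^2\|\wt\phi\|_{j+1}\|\wt u\|_{j+2}$, up to a multiple of $E$. Hence $E'\leq C(E+\|\mathcal R\|_{j+1}^2)$, and Gr\"onwall's lemma concludes.
\end{proof}

\subsection{Proof of Theorem \ref{t:wp}}

Take $\lambda=M=1$ and $\gamma=0$. Add $\iota\Delta\phi$ to the right-hand side of the first equation in \eqref{eq:W}, with $0<\iota\leq1$. The diffusion matrix is then block triangular with positive definite diagonal blocks, so the system is parabolic in the sense of Petrowski. For smooth data on the torus, such a quasilinear system has a local smooth solution, which persists while its Sobolev norms stay bounded \cite[Chapter 15]{Tay}.

The new term has the good sign in the previous proof. Thus Lemma \ref{l:stab} holds with $W^\flat=0$ and a constant $\mathcal R$. As long as $t\leq1$ and $\|W\|_{C^2}\leq\|W(0)\|_{C^2}+1$, it bounds every Sobolev norm of $W$, uniformly in $\iota$. The case $j=d+5$ bounds $\|\p_tW\|_{C^2}$. Therefore these bounds hold for a time which depends only on $\|W(0)\|_{H^{d+6}}$, and compactness gives a smooth solution as $\iota\to0$.

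Uniqueness follows from Lemma \ref{l:stab} with $\mathcal R=0$. Finally, suppose that $T<\infty$ and that $\|W\|_{C^2}$ is bounded on $[0,T)$. The lemma bounds $\|W\|_{H^{d+6}}$ on $[0,T)$, so the solution extends beyond $T$, a contradiction. \qed

\section{Finite time blow-up}\label{s:blow}

We call a triple $(\rho,u,\theta)$ \emph{symmetric} if
\[
\rho(Ox)=\rho(x),\qquad u(Ox)=Ou(x),\qquad\theta(Ox)=\theta(x)
\]
for every signed permutation matrix $O$. By uniqueness, the evolution preserves this property. A symmetric field $u$ is odd and is tangent to the faces of $[-\pi,\pi]^d$. Its gradient at $0$ commutes with every $O$, so it is a multiple of $I$. We set
\[
q(x)=\sum_{i=1}^d(1-\cos x_i),
\]
which is comparable to $|x|^2$ on $[-\pi,\pi]^d$. The notation $A\asymp B$ means $A/C\leq B\leq CA$.

\begin{thm}\label{t:main}
Let $d\geq2$, and let $(\bar\rho,\bar u,\bar\theta)$ be smooth and symmetric, with $\bar\rho,\bar\theta>0$. Assume that, for some $K_0\geq1$:
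\begin{enumerate}[(a)]
\item $\|(\log\bar\rho,\bar u,\log\bar\theta)\|_{C^3}\leq K_0$;
\item $\nabla\bar u(0)=-I$, and $\xi\cdot\big(I+\nabla\bar u(x)\big)\xi\geq q(x)|\xi|^2/K_0$ for all $x$ and $\xi$.
\end{enumerate}
Then there is $\Lambda\geq1$ with the following property. If $0<M\leq\lambda$ and $\lambda M\geq\Lambda$, the solution of \eqref{eq:GNS} with initial datum
\[
(\rho_0,u_0,\theta_0)=(\lambda\bar\rho\,,\ M\bar u\,,\ \bar\theta)
\]
has a finite lifespan $T$, with $|MT-1|\leq C/(\lambda M)$. Moreover:
\begin{enumerate}[(i)]
\item for $0\leq t<T$ and $x\in[-\pi,\pi]^d$, setting $\ell=M(T-t)+|x|^{2/3}$, one has
\[
\rho\asymp\frac\lambda{\ell^{\,d}},\qquad\theta\asymp\frac{\ell^{\,2d-2}}{(1+\lambda t)^2},\qquad|u|\leq CM,\qquad|\nabla u|\leq\frac{CM}\ell\,;
\]
\item as $t\to T^-$, the quantity $(T-t)^d\rho(t,0)$ has a finite positive limit, and
\[
(T-t)\,\nabla u(t,0)\to-I,\qquad\qquad(T-t)\,\big(\rho\sqrt\theta\big)(t,0)\to d^2/\zeta .
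\]
\end{enumerate}
There is an integer $k=k(K_0)$ such that $\Lambda$ and the other constants depend on the profile only through $K_0$ and a bound $K_1$ for $\|(\log\bar\rho,\bar u,\log\bar\theta)\|_{C^{k+3}}$.
\end{thm}

\begin{rmk}\label{r:ex}
Condition (b) holds for the trigonometric polynomial
\[
U_i(x)=-\Big(1-\frac{q(x)}{2d}\Big)\sin x_i .
\]
Indeed $0\leq q\leq2d$ and $\nabla U=\frac1{2d}\nabla q\otimes\nabla q-(1-\frac q{2d})\operatorname{diag}(\cos x_i)$, so $I+\nabla U\geq\frac q{2d}I$.

If two symmetric fields $\bar u_1,\bar u_2$ have the same gradient at $0$, then $|\nabla\bar u_1-\nabla\bar u_2|\leq C\|\bar u_1-\bar u_2\|_{C^3}\,q$. Since the normalisation $\nabla\bar u(0)=-I$ can be restored by changing $M$, the theorem covers an open set of smooth symmetric data.
\end{rmk}

\begin{rmk}
The numbers $M$ and $\lambda M$ are the initial Mach and Reynolds numbers. One may take $\bar\rho=\bar\theta=1$ and $M$ small, so the gas can be uniform and subsonic at time $0$. The cooling rate $\zeta$ can be arbitrarily small.
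\end{rmk}

\begin{rmk}
We make no claim about perturbations which break the symmetry, nor that the profile in (i) is the one seen in the simulations of \cite{KLM}. The theorem concerns the dilute equations \eqref{eq:GNS}, which have no close-packing density.
\end{rmk}

The rest of this section contains the proof of Theorem \ref{t:main}.

\subsection{Lagrangian formulation}

We use the scaling \eqref{eq:scale}, and now denote by $T$ the lifespan in the rescaled time. Set
\[
\sigma=\frac M\lambda\leq1,\qquad\qquad\delta=\frac{\veps^2}\sigma=\frac1{\lambda M}.
\]
The initial value of $(\rho,u,c)$ is $(\bar\rho,\bar u,\bar\theta^{1/2}/\sigma)$. We have to prove the result for small $\delta$. Functions on $\T^d$ are viewed as periodic functions on $\R^d$.

Let $X(t,y)$ be the flow of $u$, and $F=\nabla X$. By symmetry, $X$ is odd in $y$ and
\[
F(t,0)=\tau(t)\,I .
\]
Here $\tau(0)=1$, and $\tau>0$ on $[0,T)$ because $\det F>0$. All our weights are built from this scalar function:
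\[
s=t+\sigma,\qquad w=\tau(t)+q(y),\qquad r=\frac1{sw},\qquad h=\Big(\frac\sigma s\Big)^{1/8}\sqrt w,\qquad\eta=\frac{\veps\,w^{d-1}}h .
\]
The quantities $1/r$ and $h$ are the local scales of time and of $y$, and $\eta$ is the local Knudsen number. The normalised unknown is $Z=(P,Y,\beta)$, where
\[
P=\frac Fw,\qquad Y=s\,\p_tF,\qquad e^\beta=\frac{s}{w^{d-1}}\;c\circ X .
\]
With $n=\bar\rho/\det P$, we have
\begin{equation}\label{eq:back}
\rho\circ X=n\,w^{-d},\qquad(\nabla u)\circ X=r\,YP^{-1},\qquad(\rho c)\circ X=r\,n\,e^\beta .
\end{equation}
By Piola's identity, \eqref{eq:mom} becomes
\begin{equation}\label{eq:X}
\p_t^2X=\frac{\veps^2}{s^2\bar\rho}\,\dv\big(w^{2d-3}\,\Sigma\big),\qquad
\Sigma=\big(\nu e^\beta\,\Sy(YP^{-1})-n\,e^{2\beta}I\big)\,(\det P)\,P^{-T}.
\end{equation}
The equations for $Z$ are
\begin{equation}\label{eq:Z}
\left\{\begin{aligned}
\p_tP&=r\,(Y-s\tau'P),\\
\p_tY&=r\,wY+s\,\nabla\p_t^2X,\\
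\p_t\beta&=r\,\big(p_0+p_1e^{-\beta}-p_2e^\beta\big)+Q,
\end{aligned}\right.
\end{equation}
where
\[
p_0=w-(d-1)s\tau'-\frac{\tr(YP^{-1})}d,\qquad p_1=\frac{\nu\,|\Sy(YP^{-1})|^2}{2d\,n},\qquad p_2=\frac{\zeta n}d .
\]
The term $Q$ is given by \eqref{eq:Q}, with the substitutions
\begin{equation}\label{eq:subs}
\begin{gathered}
\nabla_x=w^{-1}P^{-T}\nabla_y,\qquad a=\frac{w^{2d-1}e^\beta}{s\,n},\\
\phi=\log n-d\log w,\qquad\psi=\beta+(d-1)\log w-\log s .
\end{gathered}
\end{equation}

For an integer $k\geq d+5$, we measure high derivatives by
\[
H(t,y)^2=h^{2k-d}\sum_{|\alpha|=k}\int_{B(y,h/4)}\Big(|\p^\alpha Z(t)|^2+\eta^2h^2|\nabla\p^\alpha P(t)|^2\Big),
\]
where $h$ and $\eta$ are evaluated at the centre $(t,y)$. We argue by continuity. Let $N\geq1$, and assume that on an interval $[0,t_*]\subset[0,T)$ one has
\begin{gather}
\|X(t)-y-t\bar u\|_{C^3}+\|\p_tX(t)-\bar u\|_{C^2}\leq\sqrt\delta,\label{B1}\\
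\|\beta(t)\|_{L^\infty}+\|H(t)\|_{L^\infty}\leq N.\label{B2}
\end{gather}

\emph{Convention on constants.} From now on, $C$ depends only on $K_0$ and on $d,\nu,\kappa,\mu,\zeta$. Constants $C_k$ may also depend on $k$ and $K_1$, and constants $C_N$ may depend on $N$ as well. We will choose first $k$, then $N$, then $\delta$. In the three lemmas below, \eqref{B1} and \eqref{B2} are assumed, $t\in[0,t_*]$, and $\delta$ is small depending on all the other constants.

\subsection{Pointwise estimates}

Evaluating \eqref{B1} at $y=0$ gives $|\tau-(1-t)|+|\tau'+1|\leq\sqrt\delta$. Since $\tau>0$, it follows that
\begin{equation}\label{est:tau}
\tfrac12\leq-\tau'\leq\tfrac32,\qquad t\leq2,\qquad\tfrac12\leq s+w\leq C,\qquad\frac1s+\frac1w\geq\frac r2 .
\end{equation}
As $|\nabla q|^2\leq2q$ and $h\leq\sqrt w$, we have
\begin{equation}\label{est:w}
|\nabla\sqrt w|\leq1,\qquad h^i|\nabla^iw|\leq C(i)\,w\quad\text{for all }i\geq1 .
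\end{equation}
The assumption $d\geq2$ enters through the inequality $w^{2d-3}\leq Cw$. In particular,
\begin{equation}\label{est:eta}
\eta^2=\delta\,\sigma^{3/4}s^{1/4}w^{2d-3}\leq C\delta\,w .
\end{equation}

\subsubsection{Estimates for the flow}

\begin{lemma}\label{l:flow}
For all $\xi\in\R^d$, one has
\begin{equation}\label{est:P}
\xi\cdot P\xi\geq|\xi|^2/C,\qquad|P|+|Y|+h|\nabla P|+h|\nabla Y|\leq C .
\end{equation}
Moreover,
\begin{gather}
|\nabla^i\p_t^2X|\leq C_N\,\delta\,\sigma^{1/2}s^{-3/2}\,w^{(1-i)/2}\qquad\text{for }0\leq i\leq3,\label{est:force}\\
|Q|+h|\nabla Q|\leq C_N\,\delta\,w\,r,\label{est:Q}
\end{gather}
and the left-hand side of \eqref{B1} is at most $C_N\delta$.
\end{lemma}

\begin{proof}
The function $F-I-t\nabla\bar u$ is even in $y$, and its $C^2$ norm is at most $C\sqrt\delta$. Subtracting its value at $y=0$, we get
\[
F=\tau I+t\,(I+\nabla\bar u)+O(\sqrt\delta\,q).
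\]
So $|F|\leq Cw$. By assumption (b), $\xi\cdot F\xi\geq\big(\tau+(t/K_0-C\sqrt\delta)\,q\big)|\xi|^2$. This is at least $w|\xi|^2/C$: for $t\geq1/4$ this is clear, and for $t\leq1/4$ we have $\tau\geq1/2$. Since $\nabla F(t,0)=0$, we also have $|\nabla F|\leq C\sqrt q$. Together with \eqref{est:w} and the bound for $\p_tX$ in \eqref{B1}, this proves \eqref{est:P}. In particular, $|P^{-1}|\leq C$ and $n\asymp1$.

Next, rescale $B(y,h/4)$ to a fixed ball, and apply Sobolev's inequality. By \eqref{B2} and \eqref{est:P},
\begin{equation}\label{est:C4}
h^i|\nabla^iZ|\leq C_kN\qquad\text{for }0\leq i\leq4 .
\end{equation}
Thus, by \eqref{est:w} and \eqref{est:C4}, each $y$-derivative in \eqref{eq:X} and in \eqref{eq:Q}, \eqref{eq:subs} costs a factor $1/h$. We obtain, for $i\leq3$,
\[
|\nabla^i\p_t^2X|\leq C_N\,\frac{\veps^2w^{2d-3}}{s^2h^{i+1}},\qquad
|Q|+h|\nabla Q|\leq C_N\,\frac{\veps^2w^{2d-3}}{s\,h^2}=C_N\,r\,\eta^2 .
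\]
The first bound gives \eqref{est:force}, because $\veps^2=\delta\sigma$ and $(s/\sigma)^{(i+1)/8}\leq(s/\sigma)^{1/2}$. The second gives \eqref{est:Q}, by \eqref{est:eta}.

It remains to integrate \eqref{est:force} in time. Note that $\int_0^\infty\sigma^{1/2}s^{-3/2}dt=2$. For $i\leq2$, we use $w\geq1/2$ when $t\leq1/4$. When $t\geq1/4$, we use $s\geq1/4$ and $\int_0^{t_*}\tau^{-1/2}dt\leq4$. This gives $\|\p_tX-\bar u\|_{C^2}\leq C_N\delta$. For $i=3$, we write
\[
\nabla^3\big(X(t)-y-t\bar u\big)=\int_0^t(t-t')\,\nabla^3\p_t^2X(t')\,dt' .
\]
By \eqref{est:tau}, $t-t'\leq2\tau(t')\leq2w(t',y)$. This cancels the factor $w^{-1}$ in \eqref{est:force}, and the integral is at most $C_N\delta$.
\end{proof}

\subsubsection{Estimates for the temperature}

The constant in the next lemma does not depend on $k$ or $N$. This is where cooling is used.

\begin{lemma}\label{l:temp}
One has $|\beta|+h|\nabla\beta|\leq C$.
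\end{lemma}

\begin{proof}
At time $0$ we have $\beta=\frac12\log\bar\theta-(d-1)\log(1+q)$, so the bound holds initially. By Lemma \ref{l:flow}, for small $\delta$,
\[
|p_i|+h|\nabla p_i|\leq C,\qquad p_1\geq0,\qquad p_2\geq1/C,\qquad|Q|+h|\nabla Q|\leq r/16 .
\]
Fix $y$, and view the last equation in \eqref{eq:Z} as an ODE. It gives $\p_t\beta\leq r\,(C+Ce^{-\beta}-e^\beta/C)$, and hence $\beta\leq C$.

For the lower bound, note that $\p_tF=-I+O(q+\sqrt\delta)$ by \eqref{B1}, and that $\tr P^{-1}>0$ by \eqref{est:P}. Using \eqref{est:tau}, we find
\[
r\,p_0=\frac1s-\frac{(d-1)\tau'}w-\frac{\tr(\p_tF\,P^{-1})}{d\,w}
\geq\frac1s+\frac1{2w}-\frac{C(q+\sqrt\delta)}w\geq\frac r8-C .
\]
So $\p_t\beta\geq r\,(\frac1{16}-Ce^\beta)-C$. Whenever $e^\beta\leq1/(16C)$, we thus have $\p_t\beta\geq-C$. Since $t\leq2$, we conclude that $\beta\geq-C$.

Finally, differentiate the equation in $y$. Since $|\beta|\leq C$ and $h|\nabla r|\leq Cr$, we get
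\[
\big|\p_t\nabla\beta+r\,(p_1e^{-\beta}+p_2e^\beta)\nabla\beta\big|\leq Cr/h .
\]
The function $h$ decreases in time, so $\p_t(h|\nabla\beta|)\leq r\,(C-h|\nabla\beta|/C)$ for almost every $t$. Therefore $h|\nabla\beta|\leq C$.
\end{proof}

\subsection{Estimates for the high derivatives}

We estimate $H$ over a time interval during which $h$ is halved. The growth over such an interval is bounded independently of $k$, while the change of scale gains a factor $2^{-k}$.

\begin{lemma}\label{l:high}
One has $H^2\leq C\,4^{-k}N^2+C_kN^{2-2/k}+C_N\delta$.
\end{lemma}

\begin{proof}
Fix $(t_0,y_0)$, and denote by $s_0,w_0,r_0,h_0,\eta_0$ the values of the weights at this point.

\medbreak
\noindent\textit{Step 1: localisation.}
Let $t_1$ be the smallest time in $[0,t_0]$ such that $h(t_1,y_0)\leq2h_0$. Both factors in the definition of $h$ decrease in time. So, on $[t_1,t_0]$, the functions $s$ and $w(\cdot,y_0)$ vary at most by the factors $2^8$ and $4$. As $|\nabla\sqrt w|\leq1$ and $h_0\leq\sqrt{w_0}$, all five weights are comparable to their values at $(t_0,y_0)$ on the cylinder $[t_1,t_0]\times B(y_0,h_0/2)$. Moreover, by \eqref{est:tau},
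\[
-\p_t\log h=\frac1{8s}-\frac{\tau'}{2w}\geq\frac r{16},\qquad\text{so that}\qquad r_0(t_0-t_1)\leq C .
\]

We pass to the variables $t'=r_0(t-t_1)$ and $y'=(y-y_0)/h_0$. In Steps 1 to 3, derivatives and norms refer to these variables, on the ball $B_{1/2}$. By Lemmas \ref{l:flow} and \ref{l:temp}, $\|Z\|_{W^{1,\infty}}\leq C$. Cover $B(y_0,h_0/2)$ by a bounded number of balls $B(y,h(t,y)/4)$ centred in it. Then \eqref{B2} and interpolation give
\begin{equation}\label{est:Hk}
\|Z\|_{H^k}\leq C_kN,\qquad\qquad\|Z\|_{H^{k-1}}\leq C_kN^{1-1/k}.
\end{equation}

\medbreak
\noindent\textit{Step 2: structure of the equations.}
By \eqref{est:w}, the $y'$-derivatives of $w/w_0$ are bounded at every order. Also
\[
\frac{\veps^2w^{2d-3}}{s\,h_0^2\,r_0}=\eta_0^2\,m,\qquad\text{with}\qquad m=\frac{s_0}s\Big(\frac w{w_0}\Big)^{2d-3}\asymp1 .
\]
We regard $\tau$ as a given function of time. In view of \eqref{eq:X} and \eqref{eq:subs}, system \eqref{eq:Z} takes the form
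\begin{equation}\label{eq:loc}
\left\{\begin{aligned}
\p_{t'}P&=G_1,\\
\p_{t'}Y&=G_2+\eta_0^2\big[\dv(\mathcal A\nabla Y+\mathcal B_1\nabla\beta+\mathcal B_2\nabla P)+R_2\big],\\
\p_{t'}\beta&=G_3+\eta_0^2\big[\dv(\mathcal D\nabla\beta+\mathcal B_3\nabla P)+R_3\big].
\end{aligned}\right.
\end{equation}
Here
\[
G=(G_1,G_2,G_3)=\frac r{r_0}\big(Y-s\tau'P\,,\ wY\,,\ p_0+p_1e^{-\beta}-p_2e^\beta\big).
\]
The coefficients $G,\mathcal A,\mathcal B_i,\mathcal D$ are functions of $(t',y',Z)$. The terms $R_i$ are polynomials of degree at most two in $\nabla Z$, with coefficients of the same kind. On the compact set of values of $Z$ given by Lemmas \ref{l:flow} and \ref{l:temp}, the quantities $\p_ZG,\mathcal A,\mathcal B_i,\mathcal D$ are bounded by $C$. The derivatives in $(y',Z)$ of all the coefficients, up to order $k+1$, are bounded by $C_k$.

The matrix $\mathcal D$ equals $\frac{2\kappa}{d}\frac{m e^\beta}{n}P^{-1}P^{-T}$. To identify $\mathcal A$, we use that $Y$ is a gradient, so $\p_lY_{ij}=\p_jY_{il}$. The terms containing $\nabla^2Y$ can then be written as $\nu me^\beta/n$ times the operator $L$ applied to each column of $Y$, with $\nabla$ replaced by $P^{-T}\nabla$ and $P$ frozen. Thus $\mathcal A$ acts column by column, with quadratic form
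\[
\Xi\ \longmapsto\ \frac{\nu me^\beta}n\Big(|\Xi P^{-1}|^2+\Big(1-\frac2d\Big)\big(\tr(\Xi P^{-1})\big)^2\Big).
\]
Therefore $\mathcal A$ and $\mathcal D$ are positive definite, with lower bound $1/C$.

\medbreak
\noindent\textit{Step 3: energy estimate.}
Fix $\alpha$ with $|\alpha|=k$. By the chain rule, $\p^\alpha G-\p_ZG\,\p^\alpha Z$ is a sum of bounded coefficients times products of derivatives of $\nabla Z$, of total order at most $k-2$. Since $\|Z\|_{W^{1,\infty}}\leq C$, the Gagliardo--Nirenberg inequalities and \eqref{est:Hk} give
\[
\|\p^\alpha G-\p_ZG\,\p^\alpha Z\|_{L^2}\leq C_k\big(1+\|Z\|_{H^{k-1}}\big)\leq C_kN^{1-1/k}.
\]
For the terms multiplied by $\eta_0$, rough bounds are enough. If $\mathcal M$ is any of $\mathcal A,\mathcal B_i,\mathcal D$, then
\[
\|[\p^\alpha,\mathcal M]\nabla Z\|_{L^2}+\|R_i\|_{H^{k-1}}+\|\nabla\p^\alpha G_1-\p_ZG_1\nabla\p^\alpha Z\|_{L^2}\leq C_N .
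\]

Fix $\chi\in C_c^\infty(B_{1/2})$, with $0\leq\chi\leq1$ and $\chi=1$ on $B_{1/4}$. For $v\in\{P,Y,\beta\}$, set $D_v=\eta_0\|\chi\nabla\p^\alpha v\|_{L^2}$, and let
\[
\Gamma=C\|\chi\p^\alpha Z\|_{L^2}^2+C_kN^{2-2/k}+C_N\eta_0^2 .
\]
We apply $\p^\alpha$ to \eqref{eq:loc} and test against $\chi^2\p^\alpha Z$. In the terms with $\eta_0^2$ we integrate by parts once; for $R_i$, this means moving one of the derivatives in $\p^\alpha$. The commutators, the terms $R_i$ and the terms containing $\nabla\chi$ contribute at most $C_N\eta_0(D_Y+D_\beta+D_P+\eta_0)$, and $D_Y$ does not occur in the equation for $\beta$. We also apply $\nabla\p^\alpha$ to the first equation and test against $\eta_0^2\chi^2\nabla\p^\alpha P$. By Young's inequality, we obtain
\begin{align*}
\frac d{dt'}\|\chi\p^\alpha P\|_{L^2}^2&\leq\Gamma,\\
\frac d{dt'}D_P^2&\leq CD_P(D_P+D_Y)+\Gamma,\\
\frac d{dt'}\|\chi\p^\alpha Y\|_{L^2}^2+\frac{D_Y^2}C&\leq C(D_\beta^2+D_P^2)+\Gamma,\\
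\frac d{dt'}\|\chi\p^\alpha\beta\|_{L^2}^2+\frac{D_\beta^2}C&\leq CD_P^2+\Gamma .
\end{align*}
The constants $C$ involve only the bounds for $\p_ZG,\mathcal A,\mathcal B_i,\mathcal D$ and the ellipticity, so they do not depend on $k$. Let
\[
E_\alpha=\|\chi\p^\alpha P\|_{L^2}^2+D_P^2+\|\chi\p^\alpha Y\|_{L^2}^2+A\|\chi\p^\alpha\beta\|_{L^2}^2,
\]
with $A$ large depending on $C$. The terms $CD_\beta^2$ and $CD_PD_Y$ are absorbed as in Lemma \ref{l:stab}, and
\[
\frac d{dt'}E_\alpha\leq CE_\alpha+C_kN^{2-2/k}+C_N\eta_0^2 .
\]

\medbreak
\noindent\textit{Step 4: the gain.}
The interval of $t'$ has length at most $C$. We apply Gr\"onwall's lemma, sum over $\alpha$ and use \eqref{est:eta}. This gives
\[
H(t_0,y_0)^2\leq C\sum_{|\alpha|=k}E_\alpha\big|_{t'=0}+C_kN^{2-2/k}+C_N\delta .
\]
If $t_1=0$, the sum is at most $C_k$, because at time $0$ we have $P=I/(1+q)$, $Y=\sigma\nabla\bar u$, and $\beta$ as in Lemma \ref{l:temp}. If $t_1>0$, then $h(t_1,y_0)=2h_0$. In this case $B(y_0,h_0/2)$ is exactly the ball in the definition of $H(t_1,y_0)$, and $\eta_0\leq C\eta(t_1,y_0)$. So the sum is at most $C\,2^{d-2k}H(t_1,y_0)^2\leq C4^{-k}N^2$.
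\end{proof}

\subsection{End of the proof}

Choose $k\geq d+5$ so that the first term in Lemma \ref{l:high} is at most $N^2/64$. This choice depends on the profile only through $K_0$. Then choose $N$ so large that the second term is at most $N^2/64$, that the constant of Lemma \ref{l:temp} is at most $N/4$, and that \eqref{B2} is strict at time $0$. Finally, take $\delta\leq1/\Lambda$ with $\Lambda$ large.

By Lemmas \ref{l:flow}, \ref{l:temp} and \ref{l:high}, inequalities \eqref{B1} and \eqref{B2} then imply the same inequalities with their right-hand sides halved. Their left-hand sides are continuous on $[0,T)$. Hence they hold on all of $[0,T)$, and so do the three lemmas. From here on, $k$ and $N$ are fixed and constants may depend on them.

By \eqref{est:tau}, $T\leq2$. Suppose that $\tau$ stays bounded away from $0$. Then so do $w$ and $h$, and \eqref{eq:back}, \eqref{est:P} and \eqref{est:C4} show that $\|W\|_{C^2}$ is bounded on $[0,T)$. This contradicts Theorem \ref{t:wp}. Thus $\tau(t)\to0$ as $t\to T^-$, and $\tau\asymp T-t$. Lemma \ref{l:flow} gives $|\tau-(1-t)|\leq C\delta$, so $|T-1|\leq C\delta$.

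\medbreak
\noindent\textit{Proof of (i).}
The flow maps $[-\pi,\pi]^d$ onto itself. For $y$ in this cube, $X(t,y)=\int_0^1F(t,zy)\,y\,dz$. By \eqref{est:P}, we get $|X|\leq Cw|y|$ and $y\cdot X\geq w|y|^2/C$. So $|X|\asymp w|y|$. Considering separately $|y|^2\leq\tau$ and $|y|^2\geq\tau$, we find
\[
w\asymp T-t+|X|^{2/3}.
\]
On the other hand, along the flow we have $\rho\asymp w^{-d}$, $c\asymp w^{d-1}/(t+\sigma)$, $|u|\leq C$ and $|\nabla u|=|\p_tF\,F^{-1}|\leq C/w$. Undoing the scaling \eqref{eq:scale} gives (i).

\medbreak
\noindent\textit{Proof of (ii).}
We now evaluate the equations at the origin. There $\nabla u=gI$ with $g=\tau'/\tau$, so that $\Sy(\nabla u)=0$. With $\omega=(\rho c)(t,0)$, we obtain the exact form of \eqref{eq:ODE}:
\[
g'=-g^2+\frac{\tau''}\tau,\qquad\qquad\omega'=-(d+1)\,g\,\omega-\frac\zeta d\,\omega^2+Q(t,0)\,\omega .
\]
By \eqref{est:force} with $i=1$ and by \eqref{est:Q}, both $\tau''$ and $Q(t,0)$ are bounded on $[0,T)$. Hence $\tau'$ has a negative limit at $T$. It follows that $(T-t)g\to-1$, and that $(T-t)^d\rho(t,0)=\bar\rho(0)\big((T-t)/\tau\big)^d$ has a finite positive limit.

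Let $\Theta(t)=\exp\int_0^tQ(t',0)\,dt'$, which also has a finite positive limit. The equation for $\omega$ is equivalent to
\[
\frac d{dt}\Big(\frac{\Theta}{\tau^{d+1}\,\omega}\Big)=\frac\zeta d\,\frac\Theta{\tau^{d+1}} .
\]
Integrating, we find $1/\omega=\big(\zeta/d^2+o(1)\big)(T-t)$. These statements are unchanged by the scaling \eqref{eq:scale}, and Theorem \ref{t:main} is proved. \qed

\section{The case of nearly homogeneous data}\label{s:small}

For fixed $\lambda$, Theorem \ref{t:main} requires a velocity of size at least $\Lambda/\lambda$. We now show that the instability of \eqref{eq:HCS} can supply this velocity.

\begin{thm}\label{t:small}
Let $d\geq2$. There is $\lambda_0$ such that, for each $\lambda\geq\lambda_0$, every neighbourhood of $(\lambda,0,1)$ in $C^\infty(\T^d)$ contains an initial datum whose solution of \eqref{eq:GNS} has a finite lifespan $T$ and satisfies conclusion (ii) of Theorem \ref{t:main}. In particular,
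\[
\lim_{t\to T^-}\rho(t,0)=+\infty,\qquad\qquad\lim_{t\to T^-}\theta(t,0)=0 .
\]
\end{thm}

\begin{proof}
Let $\veps=1/\lambda$. A triple $(\phi,u,\psi)$ solves \eqref{eq:W} with $\gamma=0$ for $t>0$ if and only if
\begin{equation}\label{eq:log}
W=(\phi,v,\varphi):=(\phi\,,\ t\,u\,,\ \psi+\log t)
\end{equation}
solves \eqref{eq:W} with $\gamma=1$ in the time variable $z=\log t$. The homogeneous cooling state becomes the steady state $W_*=(0,0,\log(d/\zeta))$. The linearisation at $W_*$ is an operator with constant coefficients, $\mathcal L_\veps=\mathcal L_0+\veps^2\mathcal L'$, where
\[
\mathcal L_0(\phi,v,\varphi)=\Big(-\dv v\,,\ v\,,\ -\frac1d\dv v-\phi-\varphi\Big).
\]
This operator is triangular, with eigenvalues $1$, $0$ and $-1$. If $U$ is the field of Remark \ref{r:ex}, then
\[
\Phi=\Big(-\dv U\,,\ U\,,\ \frac{d-1}{2d}\dv U\Big)\qquad\text{satisfies}\qquad\mathcal L_0\Phi=\Phi .
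\]

\medbreak
\noindent\textit{Step 1: choice of the constants.}
By Theorem \ref{t:main} and Remark \ref{r:ex}, there are $k$, $\Lambda$ and a $C^{k+3}$ neighbourhood $\mathcal V$ of $(1,U,d^2/\zeta^2)$ such that the theorem applies, with this $\Lambda$, to every smooth symmetric profile in $\mathcal V$ with $\nabla\bar u(0)=-I$. Let $j=k+d+5$, so that $H^j\subset C^{k+3}$. Let $C_*$ be the constant of Lemma \ref{l:stab} for this $j$ and for $K=|W_*|+2$. Fix an integer $J\geq2$ with $\frac32(J+1)\geq C_*+1$. None of these choices depends on $\veps$. Below, $C_J$ denotes constants which depend only on them.

\medbreak
\noindent\textit{Step 2: an approximate solution.}
We follow \cite{Gre}. Let $\mathcal T$ be the finite-dimensional space of symmetric triples of trigonometric polynomials of degree at most $2J$. It is invariant under $\mathcal L_\veps$. For small $\veps$, the resolvent of $\mathcal L_\veps$ on $\mathcal T$ is uniformly bounded on the circles of radius $1/4$ around $1$, $0$ and $-1$, and these circles enclose the spectrum. Let $\Pi_\veps$ be the spectral projector for the first circle. Cauchy's formula gives $\|\Pi_\veps\Phi-\Phi\|\leq C_J\veps^2$ and, on $\mathcal T$,
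\[
\|e^{z\mathcal L_\veps}\|\leq C_Je^{5z/4}\quad\text{for }z\geq0,\qquad\qquad
\|e^{z\mathcal L_\veps}\Pi_\veps\|\leq C_Je^{3z/4}\quad\text{for }z\leq0 .
\]

For small $b>0$ and $z\leq0$, we set
\[
W^\flat=W_*+\sum_{i=1}^Jb^iW_i,\qquad\qquad W_1(z)=e^{z\mathcal L_\veps}\Pi_\veps\Phi .
\]
To define the other terms, insert $W^\flat$ in the nonlinear part of the equations and expand in powers of $b$. The coefficient $\mathcal N_i$ of $b^i$ is a sum of products of derivatives of $W_{i_1},\dots,W_{i_l}$, with $l\geq2$ and $i_1+\dots+i_l=i$. We put
\[
W_i(z)=\int_{-\infty}^ze^{(z-z')\mathcal L_\veps}\mathcal N_i(z')\,dz',\qquad2\leq i\leq J .
\]
By induction, $W_i$ is symmetric, has degree at most $2i$, and satisfies $\|W_i(z)\|\leq C_Je^{3iz/4}$. The integrals converge because $3i/4>5/4$. By Taylor's formula, $W^\flat$ solves \eqref{eq:W} with $\gamma=1$ up to an error $\mathcal R$ such that
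\[
\|\mathcal R(z)\|_{H^{j+1}}\leq C_J\big(b\,e^{3z/4}\big)^{J+1}.
\]
For small $b$ we also have $\|W^\flat\|_{C^{j+3}}\leq|W_*|+1$.

\medbreak
\noindent\textit{Step 3: the exact solution.}
Take any $z_1<0$, and let $W$ be the solution with $W(z_1)=W^\flat(z_1)$. It is symmetric. As long as $z\leq0$ and $\|W-W^\flat\|_{C^2}\leq1$, Lemma \ref{l:stab} and the choice of $J$ give
\[
\|(W-W^\flat)(z)\|_{H^j}^2\leq C_J\,b^{2J+2}\int_{z_1}^ze^{C_*(z-z')}e^{\frac32(J+1)z'}dz'\leq C_J\,b^{2J+2}.
\]
Let $b$ be small, independently of $z_1$ and $\veps$. By continuity and Theorem \ref{t:wp}, the solution then exists up to $z=0$, and
\[
\|W(0)-W_*-b\,\Phi\|_{C^{k+3}}\leq C_J\,b\,(b+\veps^2).
\]
Define $b'$ by $\nabla v=-b'I$ at $z=0$, $x=0$. Then $|b'-b|\leq C_Jb(b+\veps^2)$. We now fix $b$ so small that, for all small $\veps$, one has $b/2\leq b'\leq1$ and
\[
(\bar\rho,\bar u,\bar\theta):=\big(e^\phi\,,\ v/b'\,,\ e^{2\varphi}\big)\big|_{z=0}\ \in\ \mathcal V .
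\]

\medbreak
\noindent\textit{Step 4: conclusion.}
Through \eqref{eq:log} and \eqref{eq:scale}, the function $W$ defines a solution of \eqref{eq:GNS} for every value of the scaling parameter $M$. These solutions differ only by a change of the unit of time, which does not affect conclusion (ii).

First take the scaling parameter equal to $\lambda$. At the time corresponding to $z=0$, the solution equals $(\lambda\bar\rho,\lambda b'\bar u,\bar\theta)$. We have $\lambda b'\leq\lambda$, and $\lambda\cdot\lambda b'\geq\Lambda$ once $\lambda^2\geq2\Lambda/b$. So Theorem \ref{t:main} applies from that time on, for all $\lambda$ larger than some $\lambda_0$ which does not depend on $z_1$.

Now take the scaling parameter equal to $\lambda\zeta e^{z_1}/d$. At the time corresponding to $z=z_1$, the solution equals
\[
\Big(\lambda\,e^\phi\,,\ \frac{\lambda\zeta}d\,v\,,\ \frac{\zeta^2}{d^2}\,e^{2\varphi}\Big)\Big|_{z=z_1}.
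\]
We use this as the initial datum. As $z_1\to-\infty$, $W(z_1)=W^\flat(z_1)$ tends to $W_*$ in $C^\infty(\T^d)$. The datum therefore tends to $(\lambda,0,1)$ in $C^\infty(\T^d)$, which completes the proof.
\end{proof}

\end{document}
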